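# All but one component of the Riesz transform suffice for uniform rectifiability

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mu$ be an $n$-dimensional Ahlfors–David regular measure in $\mathbb R^d$, $1\le n<d$. We prove that $\mu$ is uniformly rectifiable as soon as $d-1$ of the $d$ components of its Riesz transform are bounded on $L^2(\mu)$. The number $d-1$ is optimal for every $n$ and $d$. The factor $|x|^{-n-1}$ in the kernel may be replaced by any even positive weight with the same size and smoothness.

## 1. Results

Fix integers $1\le n<d$. As in [NTV], a nonzero measure $\mu$ on $\mathbb R^d$ is *regular* with constant $C_0$ if $\mu(B(x,r))\le C_0r^n$ for all $x$ and $r$, and $\mu(B(x,r))\ge C_0^{-1}r^n$ for all $x\in\operatorname{supp}\mu$ and $r>0$. For a closed set $E$ and $x\in E$, put
$$b\beta_E(x,r)=\inf_\Pi\frac1r\Big(\sup_{y\in E\cap B(x,r)}\operatorname{dist}(y,\Pi)+\sup_{y\in\Pi\cap B(x,r)}\operatorname{dist}(y,E)\Big),$$
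where $\Pi$ runs over affine $n$-planes.

### Previous results

David and Semmes [DS1] proved that a regular measure is uniformly rectifiable if and only if all smooth odd $n$-dimensional Calderón–Zygmund convolution kernels give bounded operators on $L^2(\mu)$. They asked whether the Riesz kernel $x/|x|^{n+1}$ alone suffices. The answer is yes:

- for $n=1$, by Mattila, Melnikov and Verdera [MMV];
- for $n=d-1$, by Nazarov, Tolsa and Volberg [NTV], with later extensions to gradients of elliptic single layer potentials [PPT] and to non-regular measures [DT];
- for $2\le n\le d-2$, by a September 2026 preprint of OpenAI [O].

For $n\ge2$, all these results assume that the whole vector-valued operator is bounded. For $n=1$, the curvature method also treats separate components and some other special kernels [MPV, CMPT, CMT]. Mateu, Prat and Verdera [MPV, §6] showed that one component does not control the others when $n=2$, $d=3$. They asked, in terms of capacities, whether $d-1$ components suffice in codimension one.

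### New results

Let $e$ be the last coordinate vector, $W=e^\perp$, and $\pi$ the orthogonal projection onto $W$. Fix positive constants $A_0,A_1,\dots$. A *weight* is an even function $a\in C^\infty(\mathbb R^d\setminus\{0\})$ with
$$a(x)\ge A_0^{-1}|x|^{-n-1},\qquad|\nabla^ja(x)|\le A_j|x|^{-n-1-j}\quad(j\ge0).$$
It need not be radial or homogeneous. Put
$$T_tf(x)=\int_{|x-y|>t}a(x-y)\,\pi(x-y)f(y)\,d\mu(y),\qquad\|T\|=\sup_{t>0}\|T_t\|_{L^2(\mu)\to L^2(\mu;W)}.$$

**Theorem 1.** *Let $\mu$ be regular with support $E$, let $a$ be a weight, and suppose $\|T\|<\infty$. Then $\mu$ is uniformly rectifiable. More precisely, for all $\varepsilon_0>0$, $z\in E$ and $R>0$,*
$$\int_{B(z,R)}\int_0^R\mathbf 1_{\{b\beta_E(x,r)>\varepsilon_0\}}\frac{dr}r\,d\mu(x)\le C(1+\|T\|^2)R^n,\tag{1}$$
*where $C$ depends only on $n,d,C_0,(A_j)$ and $\varepsilon_0$.*

The choice $a=|x|^{-n-1}$ strengthens the theorems of [NTV] and [O] by removing one component from the hypothesis. By [DS1], that component is then bounded too. No further component can be removed.

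**Theorem 2.** *For every $1\le n<d$ and every subspace $W_0$ with $\dim W_0\le d-2$, there is a regular measure that is not uniformly rectifiable, although the projection of its Riesz transform onto $W_0$ is bounded on $L^2$.*

Theorem 1 also covers the kernel $x/\|x\|^{n+1}$ for every smooth norm, and it gives new cases in the plane.

**Corollary 3.** *Let $k_t(z)=(\operatorname{Re}z)^3/|z|^4+t\operatorname{Re}z/|z|^2$ with $t<-1$. A one-dimensional regular measure on $\mathbb C$ is uniformly rectifiable if and only if $k_t$ gives a bounded operator on its $L^2$ space.*

Indeed, $-k_t$ is $\operatorname{Re}z$ times a weight. The range in [CMT] is $t<-\sqrt2$ or $t>-t_0$, where $0<t_0<3/4$. We add the interval $[-\sqrt2,-1)$.

Theorem 1 extends to measures with bounded support $E$ that are regular up to scale $\operatorname{diam}E$: add Lebesgue measure on an $n$-plane at distance $\operatorname{diam}E$ from $E$, and note that the cross terms are Hilbert–Schmidt. We do not treat non-regular measures, so the capacity form of the question in [MPV] is not settled here.

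### Method

The proof in [O] propagates flatness from large to small scales. This fails when a component is missing. For example, the first Riesz component annihilates length measure on $\mathbb Z\times[0,1]$ by symmetry, and this set is flat at large scales but not at scale one.

Instead, we form a compact class of limits of hypothetical counterexamples and choose an *extremal* flat measure in it. Extremality replaces the missing equation: it freezes the density and the slope in the direction $e$. The remaining slopes are controlled by the components we have.

Several ideas are borrowed. The layers in §3 and the half-space blow-up in Lemma 6 come from [NTV]. The limit class is in the spirit of the reflectionless measures of [JN]. The stopping-time graph follows [DS1] and [Lé], and the control of its slope by normal components follows [To1]. Lemma 11 parallels the energy and Liouville argument for normalized heights in [O]. We use neither the main theorem of [NTV] nor any result of [O].

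## 2. Quoted results

Besides standard real analysis and geometric measure theory, we use three results.

**(A) Bilateral weak geometric lemma** [DS2, Theorem I.2.4]. A regular measure is uniformly rectifiable if and only if, for every $\varepsilon_0>0$, the left side of (1) is at most $C(\varepsilon_0)R^n$ for all $z,R$.

**(B) Dyadic cubes** (see [NTV, §12]). The support $E$ of a regular measure $\mu$ has nested partitions into cubes $Q$ of sizes $\ell(Q)=16^{-j}$, $j\in\mathbb Z$, with centres $z_Q\in Q$, such that
$$E\cap B(z_Q,\ell(Q)/8)\subset Q\subset B(z_Q,4\ell(Q)),$$
$$\mu\{x\in E\setminus Q:\operatorname{dist}(x,Q)<t\ell(Q)\}\le Ct^\gamma\mu(Q)\qquad(0<t<1).$$
Here $C,\gamma>0$ depend only on $n,d,C_0$.

**(C) Singular integrals on Lipschitz graphs** ([CMM], [DS1]; see also [To2]). Let $\mathbf f:\mathbb R^n\to\mathbb R^m$ be $\lambda$-Lipschitz. Let $\mathcal K(z,\xi)$ be odd and smooth on the cone $\{|\xi|<2\lambda|z|\}$, with $|\nabla^j\mathcal K|\le C_j|z|^{-n-j}$ for all $j\geq0$. Then
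$$g\mapsto\sup_{t>0}\Big|\int_{|w-v|>t}\mathcal K(w-v,\mathbf f(w)-\mathbf f(v))\,g(v)\,dv\Big|$$
is bounded on $L^q(\mathbb R^n)$ for $1<q<\infty$, with norm controlled by $n,m,q,\lambda,(C_j)$.

We write $B_R=B(0,R)$ and $\nu_{x,r}(S)=r^{-n}\nu(x+rS)$. Measures converge against compactly supported continuous functions. Fix a smooth non-increasing $\psi:[0,\infty)\to[0,1]$ that equals $1$ on $[0,\frac12]$ and $0$ on $[1,\infty)$.

## 3. Deep configurations

Fix $C_0$, $(A_j)$ and $\varepsilon>0$. A *configuration* is a triple $(\nu,a,\mathbf c)$, where $a$ is a weight, $\mathbf c\in W$, and $\nu$ is a compactly supported measure with $0\in\operatorname{supp}\nu$ and $\nu(B(x,r))\le C_0r^n$ for all $x,r$. For Lipschitz $g$, define the absolutely convergent expression
$$\mathcal R(g)=\frac12\iint(g(x)-g(y))\,a(x-y)\,\pi(x-y)\,d\nu(x)d\nu(y)-\mathbf c\int g\,d\nu.$$
For $x\in\operatorname{supp}\nu$, put
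$$q(x,r)=\sup\{r^{-n}|\mathcal R(g)|:\ g=0\text{ off }B(x,r),\ \operatorname{Lip}g\le1/r\},$$
$$N(x,r)=\int_{\min(r,1)}^1\mathbf 1_{\{b\beta_{\operatorname{supp}\nu}(x,t)>\varepsilon\}}\frac{dt}t.$$
The *rescaling at $(x,r)$* is the configuration $(\nu_{x,r},r^{n+1}a(r\,\cdot),\mathbf c)$. The quantities $q$ and $b\beta$ are invariant under rescaling.

**Definition.** For $L\ge1$, a configuration is *$L$-deep* if:

1. $\nu(B(x,r))\ge C_0^{-1}r^n$ for $x\in B_L\cap\operatorname{supp}\nu$ and $r\le L$;
2. there is a Borel set $G\subset\operatorname{supp}\nu$ with $\nu(B_L\setminus G)\le1/L$ such that every $x\in G$ satisfies $N(x,0)>L$, and $q(x,r)\le1/L$ whenever $0<r\le L$ and $N(x,r)\le L$.

So most points pass through many non-flat scales while the transform stays close to $\mathbf c$.

**Theorem 4.** *There is $L$ such that no configuration is $L$-deep.*

### Proof of Theorem 1 from Theorem 4

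Take $\varepsilon=\varepsilon_0/320$ and the corresponding $L$. Call a cube $Q$ *bad* if $b\beta_E(x,r)>\varepsilon_0$ for some $x\in Q$ and $r\in(\ell(Q)/16,\ell(Q)]$. For a bad cube,
$$b\beta_E(y,t)>\varepsilon\quad\text{for all }y\in Q,\ t\in[10\ell(Q),20\ell(Q)].\tag{2}$$
Let $m$ be a large integer depending only on $L,n,d,C_0$, and let $M=m+\lceil m^2(1+\|T\|^2)\rceil$. To prove (1), it suffices to show that every finite family $\mathcal B$ of bad cubes satisfies
$$K:=\max_{Q\in\mathcal B}\frac1{\mu(Q)}\sum_{Q'\in\mathcal B,\ Q'\subset Q}\mu(Q')\le mM.$$
Suppose $K>mM$, with the maximum attained at $Q_0$. Let $\mathcal L_0=\{Q_0\}$, and let $\mathcal L_{i+1}$ consist of the maximal cubes of $\mathcal B$ that are proper descendants of cubes of $\mathcal L_i$. Put $E_i=\bigcup\mathcal L_i$. Then $K\mu(Q_0)\le M\mu(Q_0)+K\mu(E_M)$, so $\mu(Q_0\setminus E_M)\le\mu(Q_0)/m$.

Let $\nu=\mu|_{Q_0}$, and let $F$ be a weak limit point of $T_t\mathbf 1_{Q_0}$ in $L^2(\nu)$ as $t\to0$. Then $\|F\|_2^2\le\|T\|^2\mu(Q_0)$. By antisymmetry, $\mathcal R(g)=\int(F-\mathbf c)g\,d\nu$ for any choice of $\mathbf c$.

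Define $F_i$ by replacing $F$ with its mean on each cube of $\mathcal L_i$, and leaving it unchanged off $E_i$. This is a martingale, and $F_i=F$ for large $i$. Put
$$H_j=|F_{j+2m}-F_j|+\sum_{i\ge j+2m}16^{j+2m-i}|F_{i+1}-F_i|.$$
Orthogonality gives $\sum_j\|H_j\|_2^2\le Cm\|F\|_2^2$. So we can fix $j\le M-m$ with $\|H_j\|_2^2\le C\mu(Q_0)/m$.

Let $G$ be the set of $x\in E_M$ such that

- $\sup_{r>0}r^{-n}\int_{B(x,r)}H_j\,d\nu\le m^{-1/4}$;
- $\operatorname{dist}(x,Q')\ge4^{-m}\ell(Q')$ for every $Q'\in\mathcal L_{j+m}$ not containing $x$.

By the maximal theorem and (B), $\mu(Q_0\setminus G)\le Cm^{-1/2}\mu(Q_0)$. Choose $Q\in\mathcal L_j$ with $\mu(Q\setminus G)\le Cm^{-1/2}\mu(Q)$, and let $\mathbf c$ be the value of $F_j$ on $Q$.

Let $x\in G\cap B(z_Q,\ell(Q)/32)$, let $Q_x\in\mathcal L_{j+m}$ contain $x$, and let $\ell(Q_x)\le r\le\ell(Q)/32$. Every cube of $\mathcal L_{j+m}$ meeting $B(x,r)$ has size at most $4^mr$. Hence, for $i\ge j+2m$, every cube of $\mathcal L_i$ meeting $B(x,r)$ has diameter at most $16^{j+2m-i}r$. The function $F_{i+1}-F_i$ vanishes off $E_i$ and has mean zero on each cube of $\mathcal L_i$. So any $g$ in the definition of $q(x,r)$ satisfies
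$$|\mathcal R(g)|=\Big|\int(F-F_j)g\,d\nu\Big|\le C\int_{B(x,2r)}H_j\,d\nu\le Cm^{-1/4}r^n.$$

Rescale at $(z_Q,r_0)$, where $r_0=\ell(Q)/(32L)$. By (2), the scales $t\in[\ell(Q_x),r_0]$ with $b\beta_{\operatorname{supp}\nu}(x,t)>\varepsilon$ have $dt/t$-measure at least $m\log2-\log(640L)$. This exceeds $L$ for large $m$. Thus the last display covers all radii required in the definition, and the rescaled configuration is $L$-deep for large $m$. This contradiction proves (1), and (A) gives uniform rectifiability. ∎

Sections 4–7 prove Theorem 4.

## 4. An extremal flat limit

A sequence of configurations is *deep* if its $k$-th term is $L_k$-deep for all large $k$, with $L_k\to\infty$. Write $G_k,q_k,N_k,\mathcal R_k$ for the associated objects. Suppose Theorem 4 is false, so that deep sequences exist.

**Lemma 5.** *Given a deep sequence, let $x_k\in\operatorname{supp}\nu_k$ and $r_k>0$ be bounded. Suppose that for every $R\ge1$:*

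*(i) $r_k^{-n}\nu_k(B(x_k,Rr_k)\setminus G_k)\to0$;*

*(ii) $N_k(y,r_k)\le C_R$ for all $y\in\operatorname{supp}\nu_k\cap B(x_k,Rr_k)$ and large $k$.*

*Then the rescalings at $(x_k,r_k)$ form a deep sequence. Moreover, for each $R\ge1$ we have $q_k(x_k,Rr_k)\le2^{n+1}/L_k$ for large $k$.*

*Proof.* On $B_R$, the rescaled counting function at $(y,t)$ differs from $N_k(x_k+r_ky,r_kt)$ by at most $C_R+\log^+r_k$. So the rescaled set $G_k\cap B(x_k,Rr_k)$ shows that the rescaled configuration is $R$-deep for large $k$. For the last claim, use (i) to pick $y\in G_k\cap B(x_k,r_k)$, and note that $q_k(x_k,Rr_k)\le2^{n+1}q_k(y,2Rr_k)$. ∎

Let $\mathcal C$ be the set of all limits of the measures in deep sequences. It is nonempty, and it is compact by a diagonal argument. Its members are regular with constant $C_0$ and contain $0$ in their supports. Because of the lower mass bounds, supports converge locally in the Hausdorff sense along these sequences, and along convergent sequences in $\mathcal C$. Lemma 5 with constant $r_k$ shows that $\nu_{x,r}\in\mathcal C$ whenever $\nu\in\mathcal C$, $x\in\operatorname{supp}\nu$ and $r>0$.

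**Lemma 6.** *If $\xi\in W$ is a unit vector and $\nu\in\mathcal C$ is supported in $\{y\cdot\xi\le0\}$, then every limit of $\nu_{0,r}$ as $r\to0$ is supported in $\xi^\perp$.*

*Proof.* Take a deep sequence with $\nu_k\to\nu$, and let $g_r(x)=(1-2|x|/r)_+$. The part of the double integral in $\mathcal R_k(g_r)$ over $B_r\times B_r$ is $O(r^n)$. Using the smoothness of the kernel in the rest, we get, for large $k$,
$$\frac{\mathcal R_k(g_r)}{\int g_r\,d\nu_k}=-\int_{|y|\ge r}a_k(y)\,\pi y\,d\nu_k(y)-\mathbf c_k+O(1),$$
with a constant independent of $r$. The left side tends to $0$ by Lemma 5. Subtracting these identities for two radii $r<R$ gives
$$\limsup_k\Big|\int_{r\le|y|<R}a_k(y)\,y\cdot\xi\,d\nu_k(y)\Big|\le C.$$
The contribution of $\{y\cdot\xi>0\}$ tends to $0$. The lower bound for $a_k$ therefore gives $\int|y\cdot\xi||y|^{-n-1}d\nu<\infty$. Hence, as $r\to0$,
$$\int_{B_R}|y\cdot\xi|\,d\nu_{0,r}\le R^{n+1}\int_{B_{Rr}}\frac{|y\cdot\xi|}{|y|^{n+1}}\,d\nu\to0.\qquad∎$$

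Choose a subspace $H\subset W$ of least dimension for which
$$\mathcal C_H=\{\nu\in\mathcal C:\operatorname{supp}\nu\subset H\oplus\mathbb Re\}$$
is nonempty. This class is compact and invariant under rescaling.

**Lemma 7 (lifting).** *There is $C_*$ with the following property. For $\nu\in\mathcal C_H$, $x\in\operatorname{supp}\nu$ and $w\in H$, some $y\in\operatorname{supp}\nu$ satisfies $\pi y=w$ and $|y-x|\le C_*|w-\pi x|$.*

*Proof.* We claim there is $c\in(0,1)$ such that, for every $\nu\in\mathcal C_H$ and unit $\xi\in H$, some $y\in\operatorname{supp}\nu\cap B_1$ has $y\cdot\xi\ge c$. Otherwise there are $\nu_k,\xi_k$ with $y\cdot\xi_k\le k^{-2}$ on $\operatorname{supp}\nu_k\cap B_1$. A limit of $(\nu_k)_{0,1/k}$ is then supported in a half-space $\{y\cdot\xi\le0\}$ with $\xi\in H$. Lemma 6 contradicts the minimality of $H$.

Let $t=|w-\pi x|>0$. Apply the claim to $\nu_{x,ct}$ and $\xi=(w-\pi x)/t$. We obtain $x'\in\operatorname{supp}\nu$ with $|x'-x|\le ct$ and
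$$|w-\pi x'|^2\le t^2-2c^2t^2+c^2t^2=(1-c^2)t^2.$$
Iterate and pass to the limit. ∎

Lemma 7 gives $\dim H\le n$, since $\pi$ maps an $n$-dimensional set onto $H$. Since that set lies in $H\oplus\mathbb Re$, we also have $\dim H\ge n-1$.

**Proposition 8.** *There are an $n$-dimensional subspace $X$, with orthogonal projection $P$ and Lebesgue measure $dw$, a linear map $\Gamma:X\to\mathbb R^d$, and $\theta>0$, such that $\sigma:=\Gamma_\#(\theta\,dw)$ belongs to $\mathcal C_H$ and one of the following holds.*

*(I) $X=H\oplus\mathbb Re$, $\Gamma w=w$, and $\nu\le\theta\,dw$ for every $\nu\in\mathcal C_H$.*

*(II) $X=H$ and $\Gamma w=w+(p\cdot w)e$ for some $p\in X$. If $\nu\in\mathcal C_H$ and $P$ has bounded fibres on $\operatorname{supp}\nu$, then $P_\#\nu\ge\theta\,dw$. If equality holds, then $\operatorname{supp}\nu=\{w+F(w)e:w\in X\}$ for some $F$ with $\operatorname{Lip}F\le|p|$.*

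*Proof.* Suppose $\dim H=n-1$, and put $X=H\oplus\mathbb Re$. Every $\nu\in\mathcal C_H$ has the form $\rho\,dw$ with $\rho\le C$. Blowing up at a Lebesgue point $w_0$ with $\rho(w_0)>0$ shows that $\rho(w_0)\,dw\in\mathcal C_H$. Let $\theta$ be the largest constant with $\theta\,dw\in\mathcal C_H$. Then (I) holds.

Suppose $\dim H=n$, and put $X=H$. Let $\mathcal F$ be the set of pairs $(\theta',p')$ for which the lift of $\theta'dw$ to the graph of $w\mapsto p'\cdot w$ belongs to $\mathcal C_H$. This set is compact, by Lemma 7 and regularity.

Assume that the support of some $\nu\in\mathcal C_H$ contains the graph of a Lipschitz function $F$ over an open set. Since $\nu$ is comparable to $\mathcal H^n|_{\operatorname{supp}\nu}$, its restriction to the graph is the lift of $\rho\,dw$ for some bounded $\rho>0$. Almost every $w$ is a Lebesgue point of $\rho$, a point of differentiability of $F$, and the projection of a $\nu$-density point of the graph. Blowing up there gives
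$$(\rho(w),\nabla F(w))\in\mathcal F\quad\text{for a.e. }w.\tag{3}$$

Such a graph exists. Take $\nu\in\mathcal C_H$ and put $E_w=\{t:w+te\in\operatorname{supp}\nu\}$. By Eilenberg's coarea inequality, almost every $E_w$ is locally finite. It is nonempty by Lemma 7. So there are $w_0,t_0$ and $s>0$ with $E_{w_0}\cap[t_0-3s,t_0+3s]=\{t_0\}$. For $|w-w_0|<s/(4C_*)$, Lemma 7 shows that $E_w\cap[t_0-2s,t_0+2s]$ is nonempty and lies within $s/4$ of $t_0$. By Lemma 7 again, its maximum is a $C_*$-Lipschitz function of $w$. Thus $\mathcal F\ne\emptyset$.

Choose $(\theta,p)\in\mathcal F$ with $\theta$ minimal and, for this $\theta$, with $|p|$ maximal. If $\nu\in\mathcal C_H$ has bounded fibres, then $F(w)=\max E_w$ is Lipschitz on $X$ by Lemma 7. Now (3) gives $P_\#\nu\ge\rho\,dw\ge\theta\,dw$. If equality holds, then $\nu$ is carried by this graph and $\rho=\theta$. So $|\nabla F|\le|p|$ by (3). ∎

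## 5. A stopping-time construction

Fix a deep sequence $(\nu_k,a_k,\mathbf c_k)$ with $\nu_k\to\sigma$, and put $E_k=\operatorname{supp}\nu_k$. Let $V=\Gamma X$ and $\phi(x)=x-\Gamma Px\in X^\perp$. Let $h$ be the orthogonal projection onto $H'=W\cap H^\perp$, which may be $\{0\}$. Both $\phi$ and $h$ vanish on $V$, and $h\pi=h$.

Fix a small $\eta\in(0,\varepsilon)$. **From now on the constants $c,C$ may depend on $\sigma$, but not on $\eta$ or $k$.** Limits are taken as $k\to\infty$ with $\eta$ fixed. We assume $k$ is large and often omit it from the notation.

### Localization

Identify $X$ with $\mathbb R^n$ and let $J_s=[-s,s)^n$. Put
$$E_k^*=\{x\in E_k:Px\in\overline{J_6},\ |\phi(x)|\le1\},\qquad\mu_k=\nu_k|_{E_k^*\cap P^{-1}J_4}.$$
Fix $R_0\ge10$ such that $E_k^*\subset B_{R_0/10}$ for all $k$. Consider
$$\Psi_k(x)=\int a_k(x-y)\,h(x-y)\,d(\nu_k-\mu_k)(y).$$
For fixed $s<4$, its oscillation on $E_k^*\cap P^{-1}J_s$ tends to $0$. Indeed, the contribution of $|y|<R$ tends to $0$ uniformly, because $h\to0$ on $E_k\cap B_R$. The rest has oscillation $O(1/R)$.

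We can therefore choose $s_k\uparrow4$, and then positive $\delta_k\to0$, so slowly that
$$L_k^{-1}+\operatorname*{osc}_{E_k^*\cap P^{-1}J_{s_k}}\Psi_k+\sup_{E_k\cap B_{2R_0}}|h|=o(\delta_k^2).\tag{4}$$
Put $u=h/\delta_k$, $\mathbf c_k'=(h\mathbf c_k-\Psi_k(0))/\delta_k$, and
$$\mathcal E_k(u,g)=\frac12\iint(g(x)-g(y))(u(x)-u(y))\,a_k(x-y)\,d\mu_k(x)d\mu_k(y).$$
Suppose a Lipschitz function $g$ vanishes at all points of $E_k$ outside $E_k^*\cap P^{-1}J_{s_k}$. Applying $h$ to $\mathcal R_k(g)$ gives
$$\Big|\mathcal E_k(u,g)-\mathbf c_k'\int g\,d\mu_k\Big|\le\delta_k^{-1}|\mathcal R_k(g)|+o(\delta_k)\int|g|\,d\mu_k.\tag{5}$$

### Stopping pairs

For $x\in E_k^*$ and $0<r\le R_0$, let $\beta_k(x,r)$ be the expression in the definition of $b\beta_{E_k}(x,r)$ for the particular plane $\Pi=x+V$. Call $(x,r)$ a *stopping pair* if
$$\beta_k(x,r)>\eta\qquad\text{or}\qquad\inf_b\int_{B(x,r)}|u-b|^2\,d\nu_k>r^{n+2}.$$
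Let $\tau_k(x)$ be the supremum of the radii of stopping pairs at $x$, or $0$ if there are none. This function is lower semicontinuous. By (4) and the convergence of supports, $\sup\tau_k\to0$.

Since $\eta<\varepsilon$ and $N_k(x,0)>0$ on $G_k$, we have $\tau_k>0$ on $G_k\cap E_k^*$. So we can choose $\iota_k\in(0,1/k)$ with
$$\nu_k(\Sigma_k)\ge\theta/2,\qquad\Sigma_k:=\{x\in E_k^*:Px\in J_{1/2},\ \tau_k(x)>\iota_k\}.\tag{6}$$
Define the stopping scale on $X$ by
$$\Delta_k(w)=\max\Big(\iota_k,\ \sup_{x\in E_k^*}\big(\tau_k(x)-|Px-w|\big)\Big).$$
It is positive and $1$-Lipschitz, and $\sup\Delta_k\to0$. No pair $(x,r)$ with $\Delta(Px)<r\le R_0$ is a stopping pair.

For $w\in J_5$, consider the points $x\in E_k^*$ that minimize $|Px-w|$. Let $x(w)$ be one of them with largest last coordinate; this coordinate is a Borel function of $w$. Put
$$Z(w,r)=\{y\in E_k^*:|Py-w|<r\},\qquad U=(u,\phi/\eta).$$

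Take a smooth function $D$ with $c\Delta\le D\le\Delta$ and $|\nabla^jD|\le C_j\Delta^{1-j}$. One can use a multiple of the regularized distance [St, Ch. VI, §2] from $(w,0)$ to the epigraph of $\Delta$. For $w\in J_5$, define
$$\mathbf f(w)=\frac{\int_{E_k^*}U(y)\,\psi(|Py-w|/D(w))\,d\nu_k(y)}{\int_{E_k^*}\psi(|Py-w|/D(w))\,d\nu_k(y)}\in H'\times X^\perp.$$
Let $f=f_k$ be its first component. By (4), $\|f_k\|_\infty\to0$.

**Lemma 9.** *If $\eta$ is small enough, then $\mathbf f$ is well defined, and for $x,y\in E_k^*$ and $w\in J_5$:*

*(a) $|\phi(x)-\phi(y)|\le C\eta(|Px-Py|+\Delta(Px))$;*

*(b) $|Px(w)-w|\le C\eta\Delta(w)$, and $Z(w,r)\subset B(x(w),C(r+\Delta(w)))$ for all $r>0$;*

*(c) $\int_{Z(w,r)}|U-\mathbf f(w)|^2\,d\nu_k\le Cr^{n+2}$ for all $r\ge\Delta(w)$;*

*(d) $|\nabla\mathbf f(w)|\le C$ and $|\nabla^2\mathbf f(w)|\le C/\Delta(w)$.*

*Proof.* (a) For $r=2(|x-y|+\Delta(Px))$, the pair $(x,r)$ is not stopping. So $|\phi(x-y)|\le C\eta r$. Insert $|x-y|\le C|Px-Py|+|\phi(x-y)|$ and absorb the last term.

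(b) Let $x=x(w)$ and $t=|Px-w|$, which tends to $0$ uniformly. Put $r=2(|\Gamma(w-Px)|+\Delta(Px))$. The pair $(x,r)$ is not stopping, so some point of $E_k$ lies within $\eta r$ of $x+\Gamma(w-Px)$. That point belongs to $E_k^*$. Hence $t\le\eta r\le C\eta(t+\Delta(w))$, which gives the first claim. The second follows from (a).

(c) By (b), the denominator defining $\mathbf f(w)$ is comparable to $\Delta(w)^n$, and $\nu_k(Z(w,r))$ is comparable to $r^n$ for $\Delta(w)\le r\le R_0$. Also,
$$\inf_b\int_{Z(w,r)}|U-b|^2\,d\nu_k\le Cr^{n+2}\qquad(r\ge\Delta(w)).$$
For the component $\phi/\eta$, this follows from (a). For $u$, use the non-stopping pair $(x(w),Cr)$ if $Cr\le R_0$, and use $\sup_{E_k^*}|u|\to0$ otherwise. Telescoping the means of $U$ over the sets $Z(w,2^i\Delta(w))$ gives (c) for $r\le R_0$. For larger $r$, we have $Z(w,r)=Z(w,R_0)$.

(d) Subtract the constant $\mathbf f(w)$ from $U$ and differentiate. The $j$-th derivatives of the normalized averaging kernel are $O(\Delta(w)^{-n-j})$. Apply (c) with $r=\Delta(w)$. ∎

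We will prove that $c\le\|\nabla f_k\|_{L^2(J_1)}\le C\eta+o(1)$, which is impossible for small $\eta$.

## 6. Typical blow-ups

A statement about sequences $(w_k)$ holds *typically* if there are sets $Y_k\subset J_4$ with $|J_4\setminus Y_k|\to0$ such that it holds for every choice of $w_k\in Y_k$. For example, $b_k(w_k)\to0$ typically if and only if $b_k\to0$ in measure on $J_4$.

Given $w_k$, write
$$x_k=x(w_k),\quad r_k=\Delta_k(w_k),\quad\hat\nu_k=(\nu_k)_{x_k,r_k},\quad\hat\mu_k=(\mu_k)_{x_k,r_k}.$$

The *Whitney cubes* are the maximal half-open dyadic cubes $I\subset J_4$ with $\operatorname{diam}I\le\frac1{100}\inf_I\Delta_k$. They form a finite partition of $J_4$, and the side length $\ell(I)$ is comparable to $\Delta_k$ on $I$. Let $\rho_k$ be the function equal to $\mu_k(P^{-1}I)/|I|$ on each $I$. By Lemma 9(b), $\rho_k\le C$.

**Lemma 10.** *We have $\rho_k\to\theta$ in $L^2(J_4)$. Typically, $\hat\nu_k\to\sigma$ and $P_\#\hat\mu_k\to\theta\,dw$. Typically, for each $R\geq1$ and large $k$, we also have*
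$$E_k\cap B(x_k,Rr_k)\subset E_k^*\cap P^{-1}J_{s_k},\qquad q_k(x_k,Rr_k)\le2^{n+1}/L_k.\tag{7}$$

*Proof.* **Step 1: typical limits belong to $\mathcal C_H$.** The measure $P_\#(\nu_k|_{E_k^*\setminus G_k})$ has mass at most $1/L_k$. So its Hardy–Littlewood maximal function at $w_k$ typically tends to $0$. This gives condition (i) of Lemma 5.

If $y\in E_k\cap B(x_k,Rr_k)$, then $\Delta(Py)\le(R+2)r_k$. Hence $b\beta_{E_k}(y,t)\le\eta<\varepsilon$ for $(R+2)r_k<t\le1$, and $N_k(y,r_k)\le\log(R+2)$. This gives (ii).

So the rescaled sequence is typically deep, and the second part of (7) holds. The first part holds if we also require $\operatorname{dist}(w_k,X\setminus J_{s_k})\ge(\sup\Delta_k)^{1/2}$. In particular, $\hat\mu_k=\hat\nu_k$ on any fixed ball for large $k$.

Let $\nu\in\mathcal C$ be a subsequential limit of $\hat\nu_k$. For $R\ge3$ the pair $(x_k,Rr_k)$ is not stopping, so
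$$\inf_b\int_{B_R}|h-b|^2\,d\hat\nu_k\le\delta_k^2R^{n+2}.$$
Thus $h$ is constant on $\operatorname{supp}\nu$, and the constant is $h(0)=0$. Hence $\nu\in\mathcal C_H$.

By Lemma 9(a), all the measures $\hat\mu_k$ are supported in $\{|\phi(y)|\le C(|Py|+1)\}$. The map $P$ is proper on this set. So $\nu$ has bounded fibres, and $P_\#\hat\mu_k\to P_\#\nu$ along the subsequence.

**Step 2: the density.** After rescaling, the Whitney cubes containing $w_k$ converge along subsequences to nondegenerate cubes. By Proposition 8, we typically have $\limsup\rho_k(w_k)\le\theta$ in case (I), and $\liminf\rho_k(w_k)\ge\theta$ in case (II). So either the positive or the negative part of $\rho_k-\theta$ tends to $0$ in $L^1(J_4)$. Since
$$\int_{J_4}\rho_k=\mu_k(\mathbb R^d)\to\theta|J_4|,$$
it follows that $\rho_k\to\theta$ in $L^1$, and hence in $L^2$.

For $R\ge1$, take the dyadic cube containing $w_k$ with side in $[Rr_k,2Rr_k)$. Let $Q_k^R$ be its union with its $3^n-1$ neighbours. It contains the ball of radius $Rr_k$ about $w_k$ in $X$. Every Whitney cube meeting it has side less than $Rr_k$, so for large $k$ it is a union of Whitney cubes. The maximal theorem gives:

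$(*)$ *If $b_k\to0$ in $L^1(J_4)$, then typically the means of $b_k$ over $Q_k^R$ tend to $0$ for every $R$.*

Apply this to $\rho_k-\theta$. Let $Q^R$ be a subsequential limit of the rescaled cubes $Q_k^R$. Then
$$P_\#\nu(\operatorname{int}Q^R)\le\theta|Q^R|\le P_\#\nu(\overline{Q^R}).$$
Together with the one-sided inequality of Proposition 8, this forces $P_\#\nu=\theta\,dw$ inside $Q^R$. Since $R$ is arbitrary, $P_\#\nu=\theta\,dw$. In case (I), this says $\nu=\sigma$.

**Step 3: the slope in case (II).** By Proposition 8, the support of each typical limit $\nu$ is the graph of a function $F$ with $F(0)=0$ and $\operatorname{Lip}F\le|p|$.

Let $t_k(w)=x(w)\cdot e$. Along the subsequence defining $\nu$, the functions
$$v\mapsto\big(t_k(Px_k+r_kv)-x_k\cdot e\big)/r_k$$
converge locally uniformly to $F$. Indeed, if $v_k\to v$, the rescaled points $x(Px_k+r_kv_k)$ stay bounded by Lemma 9. Their limit points lie in $\operatorname{supp}\nu$. They project to $v$, because $x(\cdot)$ minimizes projected distance and $P(\operatorname{supp}\nu)=X$.

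Define $p_k$ on each Whitney cube $I$ to be $|I|^{-1}\int_{\partial I}t_k\,\mathbf n$, where $\mathbf n$ is the outer normal. By Lemma 9, $t_k$ oscillates by at most $C\ell(I)$ on $\overline I$, so $|p_k|\le C$. If a cube $Q$ is a union of Whitney cubes, the interior faces cancel, and
$$\int_Qp_k=\int_{\partial Q}t_k\,\mathbf n.\tag{8}$$
By the divergence theorem for $F$, typically $\limsup|p_k(w_k)|\le|p|$. Since $t_k(w)\to p\cdot w$ uniformly, (8) gives $\int_{J_4}(p_k-p)\to0$. Therefore
$$\int_{J_4}|p_k-p|^2=\int_{J_4}(|p_k|^2-|p|^2)-2p\cdot\int_{J_4}(p_k-p)\le o(1).$$
By $(*)$ and (8), typically the mean of $\nabla F$ over every $Q^R$ equals $p$. As $|\nabla F|\le|p|$, we get $\nabla F=p$ almost everywhere. Thus $\nu=\sigma$. ∎

In particular, typically $(Px_k-w_k)/r_k\to0$, because $P(\operatorname{supp}\sigma)=X$.

For a weight $a$, define an operator on $X$ by
$$\Lambda_ag(w)=\mathrm{p.v.}\int_X(g(w)-g(v))\,a(\Gamma(w-v))\,dv.$$
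Its Fourier multiplier satisfies
$$c|\xi|\le m_a(\xi)=\int_X(1-\cos\xi\cdot z)\,a(\Gamma z)\,dz\le C|\xi|.\tag{9}$$
The multiplier is smooth away from $0$. To see this, split the integral with a smooth cutoff and integrate by parts in the outer piece.

**Lemma 11.** *Let $\hat u_k(y)=(u(x_k+r_ky)-f(w_k))/r_k$. Typically, for every $R\geq1$ and $0<t<1$,*
$$\limsup_k\iint_{x,y\in B_R,\ |x-y|<t}\frac{|\hat u_k(x)-\hat u_k(y)|}{|x-y|^n}\,d\hat\mu_kd\hat\mu_k\le C_R\sqrt t,\tag{10}$$
$$\int_{B_R}|\hat u_k(y)-\nabla f(w_k)Py|^2\,d\hat\mu_k(y)\to0.\tag{11}$$
*Typically, we also have*
$$\sup_{|v-w_k|\le r_k/2}|\nabla f(v)-\nabla f(w_k)|\to0,\qquad r_k^{-n-1}\int_{Z(w_k,r_k/2)}|U-\mathbf f\circ P|\,d\mu_k\to0.\tag{12}$$

*Proof.* Take any sequence satisfying Lemma 10. It suffices to prove the assertions along a further subsequence of any given subsequence. So assume that the rescaled weights $\hat a_k$ converge locally smoothly away from $0$ to a weight $a$. Let $\hat{\mathcal E}_k$ be the form defined by $\hat a_k$ and $\hat\mu_k$. We treat one scalar component of $\hat u_k$ at a time.

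By Lemma 9(c),
$$\int_{B_R}|\hat u_k|^2\,d\hat\mu_k\le CR^{n+2}\qquad(R\ge1).\tag{13}$$
By (4), (5) and (7), for each $R$ and all Lipschitz $g$ vanishing off $B_R$,
$$\Big|\hat{\mathcal E}_k(\hat u_k,g)-\mathbf c_k'\int g\,d\hat\mu_k\Big|\le o(\delta_k)\operatorname{Lip}g.\tag{14}$$

Suppose also that $\int g\,d\hat\mu_k=0$. For $S\ge2R$, let $\hat{\mathcal E}_k^S$ be the part of the form over $B_S\times B_S$. The remaining part equals
$$\int g(x)\int_{|y|\ge S}\Big[\hat u_k(x)\hat a_k(x-y)-\hat u_k(y)\big(\hat a_k(x-y)-\hat a_k(y)\big)\Big]d\hat\mu_k(y)\,d\hat\mu_k(x).$$
By (13), $\int_{|y|\ge S}|\hat u_k(y)||y|^{-n-2}d\hat\mu_k\le C/S$. Therefore
$$|\hat{\mathcal E}_k^S(\hat u_k,g)|\le o(\delta_k)\operatorname{Lip}g+\frac CS\int|g|\,(|\hat u_k|+R)\,d\hat\mu_k.\tag{15}$$

**Energy bound.** Let $\zeta(x)=\psi(|x|/2R)$. Put $v=\hat u_k-b$, where $b$ is chosen so that $\int\zeta^2v\,d\hat\mu_k=0$. Then $|b|\le C_R$. The function $g=\zeta^2v$ has $\operatorname{Lip}g\le C_R/\delta_k$, because $\hat u_k$ is affine with gradient at most $1/\delta_k$. So (15), with $2R$ in place of $R$, gives $|\hat{\mathcal E}_k^{4R}(v,g)|\le C_R$ for large $k$. Now use
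$$(v(x)-v(y))(g(x)-g(y))=\big((\zeta v)(x)-(\zeta v)(y)\big)^2-v(x)v(y)(\zeta(x)-\zeta(y))^2.$$
The last term contributes at most $C\iint_{B_{4R}\times B_{4R}}|v(x)|^2|x-y|^{1-n}d\hat\mu_kd\hat\mu_k\le C_R$. Hence
$$\iint_{B_R\times B_R}\frac{|\hat u_k(x)-\hat u_k(y)|^2}{|x-y|^{n+1}}\,d\hat\mu_kd\hat\mu_k\le C_R.\tag{16}$$
Cauchy–Schwarz and the upper mass bound give (10).

**The weak limit is affine.** By (13), we may assume $\hat u_k\hat\mu_k\to(u_\infty\circ P)\sigma$, where $\int_{|w|<R}|u_\infty|^2\,dw\le CR^{n+2}$ for $R\ge1$.

Let $g\in C_c^\infty(X)$ have integral zero. Multiply $g\circ P$ by $\psi(|\phi|)$ to make it compactly supported. Subtract an $o(1)$ multiple of a fixed bump to make its $\hat\mu_k$-mean zero, and insert the result in (15). Multiplying the kernel by $1-\psi(|x-y|/t)$ causes an error $O_S(\sqrt t)$, by (10). The truncated integral passes to the limit as $k\to\infty$. Letting $t\to0$ and then $S\to\infty$, we obtain
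$$\int_Xu_\infty\,\Lambda_ag=0.\tag{17}$$

For a Schwartz function $g$ of integral zero, $(1+|w|)^{n+2}|\Lambda_ag(w)|$ is bounded by a Schwartz seminorm of $g$. Also $\int|u_\infty|(1+|w|)^{-n-2}dw<\infty$. So (17) extends to all such $g$. Since $m_a$ is smooth and nonzero away from $0$, the Fourier transform of $u_\infty$ is supported at $0$. Thus $u_\infty$ is a polynomial, and its growth forces it to be affine.

**Strong convergence.** Let $\hat u_k^t(x)$ be the mean of $\hat u_k$ with respect to $\psi(|x-y|/t)\,d\hat\mu_k(y)$. By (16) and the lower mass bound,
$$\int_{B_R}|\hat u_k-\hat u_k^t|^2\,d\hat\mu_k\le C_Rt.$$
For fixed $t$, weak convergence gives $\hat u_k^t-u_\infty\circ P\to0$ uniformly on $B_R\cap\operatorname{supp}\hat\mu_k$, since symmetric averages on $V$ reproduce affine functions. Hence $\int_{B_R}|\hat u_k-u_\infty\circ P|^2d\hat\mu_k\to0$.

For $|v|\le1/2$, the quantity $(f(w_k+r_kv)-f(w_k))/r_k$ is an average of $\hat u_k$ at a scale comparable to $1$. By the same symmetry, it tends to $u_\infty(v)$. By Lemma 9(d), this convergence holds in $C^1$. So $u_\infty(0)=0$ and $\nabla f(w_k)\to\nabla u_\infty$. This proves (11), the first part of (12), and its second part for the component $u$.

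Finally, $\phi(y)-\phi(x_k)=o(r_k)$ uniformly on $Z(w_k,2r_k)$, because the rescaled supports converge to $V$. This proves the second part of (12) for the component $\phi/\eta$. ∎

## 7. Two incompatible estimates

**Lemma 12.** $\liminf_k\|\nabla f_k\|_{L^2(J_1)}\ge c$.

*Proof.* Let $x\in\Sigma_k$. If $\Delta(Px)>2\tau(x)$, there is $x_1\in E_k^*$ with $\tau(x_1)-|Px_1-Px|>2\tau(x)$. Repeat with $x_1$ in place of $x$. The value of $\tau$ at least doubles each time, so the process ends at a point $x'$ with
$$\Delta(Px')\le2\tau(x'),\qquad|Px-Px'|\le2\tau(x').$$

The balls $B(Px',3\tau(x'))$ in $X$ cover $P\Sigma_k$. Choose a disjoint subfamily whose fivefold dilates cover $P\Sigma_k$. By (6) and Lemma 9(b), $\sum\tau(x')^n\ge c$ over this subfamily. So the union $\Omega_k\subset J_1$ of the corresponding balls $B(Px',\tau(x')/2)$ has $|\Omega_k|\ge c$.

On such a ball, $\tau(x')/2\le\Delta\le5\tau(x')/2$. Thus each $w\in\Omega_k$ has a stopping pair $(x',r)$ with
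$$|Px'-w|\le\Delta(w),\qquad\Delta(w)/5\le r\le2\Delta(w).$$

Take a typical sequence with $w_k\in\Omega_k$. By Lemma 10, these stopping pairs have $\beta_k(x',r)\to0$. So for large $k$ they satisfy the second stopping condition. By (11),
$$r^{n+2}<\int_{B(x',r)}|u-f(w_k)|^2\,d\nu_k\le C\big(|\nabla f(w_k)|^2+o(1)\big)r^{n+2}.$$
Hence $|\nabla f_k|\ge c$ on $\Omega_k$ outside a set of measure $o(1)$. ∎

**Lemma 13.** $\limsup_k\|\nabla f_k\|_{L^2(J_1)}\le C\eta$.

*Proof.* For $z\in X\setminus\{0\}$ and $\xi=(\xi_1,\xi_2)\in H'\times X^\perp$, put
$$\mathcal K(z,\xi)=\xi_1\,a_k(\Gamma z+\eta\xi_2).$$
Then $(u(x)-u(y))a_k(x-y)=\mathcal K(Px-Py,U(x)-U(y))$ when $Px\ne Py$. Since $|\Gamma z+\eta\xi_2|\ge|z|$, we have
$$|\mathcal K(z,\xi)-\mathcal K(z',\xi')|\le C\,\frac{|z-z'|+|\xi-\xi'|}{|z|^{n+1}}\quad\text{if }|\xi|\le C|z|,\ |z-z'|\le|z|/2.\tag{18}$$
No restriction on $\xi'$ is needed, because $\mathcal K$ is linear in $\xi_1$. Write
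$$K_f(w,v)=\mathcal K(w-v,\mathbf f(w)-\mathbf f(v)),\qquad\chi_w(v)=\psi(2|v-w|/\Delta(w)).$$

**Step 1: transfer of the equation to the graph.** We claim that
$$\int_{J_4}K_f(w,v)(1-\chi_w(v))\rho_k(v)\,dv-\mathbf c_k'\to0\quad\text{in measure on }J_2.\tag{19}$$

For each Whitney cube $I$, define
$$\alpha_I=\ell(I)^{-n-1}\Big(\int_{P^{-1}I}|U-\mathbf f\circ P|\,d\mu_k+\sup_{\operatorname{Lip}\varphi\le1}\Big|\int_I\varphi\,d(P_\#\mu_k-\rho_k\,dv)\Big|\Big).$$
Lemma 9 gives $\alpha_I\le C$. By Lemma 10 and (12), typically $\alpha_I\to0$ for the cube containing $w_k$. Hence the function
$$\mathcal M_k(w)=\sum_I\frac{\alpha_I\,\ell(I)^{n+1}}{(\ell(I)+\operatorname{dist}(w,I))^{n+1}}$$
satisfies $\|\mathcal M_k\|_1\le C\sum_I\alpha_I|I|\to0$.

Take a typical sequence $w=w_k\in J_2$ with $\mathcal M_k(w_k)\to0$. Write $r=r_k$ and $\chi=\chi_w\circ P$. Fix $\kappa\in(0,1/8)$ and let
$$g(x)=\psi\Big(\frac{|Px-w|}{\kappa r}\Big)\,\psi\Big(\frac{|x-x_k|}{C_1r}\Big),$$
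where $C_1$ is so large that the second factor equals $1$ on $Z(w,r)$. By Lemma 10, $\bar g:=\int g\,d\mu_k\ge c\kappa^nr^n$ for large $k$. By (14), $\mathcal E_k(u,g)/\bar g=\mathbf c_k'+o(1)$.

Split the integral $\mathcal E_k(u,g)$ using the factors $\chi(x)\chi(y)$ and $1-\chi(x)\chi(y)$. The first part is $o(r^n)$. To see this, rescale, cut out the diagonal using (10), and pass to a subsequential limit using (11). In the limit the measure is $\sigma$, the height is linear, and $g$, $\chi$ and the weight are even. So the integral vanishes by the symmetry $(x,y)\mapsto(-x,-y)$.

By antisymmetry, the second part equals
$$\int g(x)\int\mathcal K(Px-Py,U(x)-U(y))\,(1-\chi(y))\,d\mu_k(y)\,d\mu_k(x).$$
Here $|Px-w|\le\kappa r$ and $|Py-w|\ge r/4$. By (18), replacing the kernel by $K_f(w,Py)$ changes it by at most
$$C\,\frac{|Px-w|+|U(x)-\mathbf f(w)|+|U(y)-\mathbf f(Py)|}{|Py-w|^{n+1}}.$$
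By (12) and Lemma 9(d), the first two terms in the numerator have $g\,d\mu_k$-mean at most $(C\kappa+o(1))r$. Also $\int_{|Py-w|\ge r/4}|Py-w|^{-n-1}d\mu_k\le C/r$. So these terms contribute at most $(C\kappa+o(1))\bar g$.

If a Whitney cube $I$ contains a point $v$ with $|v-w|\ge r/4$, then $\operatorname{diam}I\le|v-w|/20$. So the third term contributes at most $C\mathcal M_k(w)\bar g$. On such a cube, the function $K_f(w,\cdot)(1-\chi_w)$ has Lipschitz constant at most $C(\ell(I)+\operatorname{dist}(w,I))^{-n-1}$. So replacing $P_\#\mu_k$ by $\rho_k\,dv$ costs a further $C\mathcal M_k(w)\bar g$.

Thus the expression in (19) is at most $C\kappa+o(1)$ in absolute value at $w_k$. Since $\kappa$ is arbitrary, (19) follows.

**Step 2: linearization.** Write $\mathcal K=\mathcal K_0+\eta\mathcal K_1$, where
$$\mathcal K_0=\xi_1a_k(\Gamma z),\qquad\mathcal K_1=\xi_1\int_0^1\xi_2\cdot\nabla a_k(\Gamma z+s\eta\xi_2)\,ds.$$
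Extend $\mathbf f$ to a Lipschitz map on $X$. The three kernels satisfy the hypotheses of (C), uniformly in $k$ and $\eta$. The cutoff $1-\chi_w$ is an average of sharp truncations, so (C) controls all the truncated integrals below.

Since $\rho_k\to\theta$ in $L^2$, we may replace $\rho_k$ by $\theta$ in (19). The contribution of $\eta\mathcal K_1$ then has $L^4$ norm at most $C\eta$.

In the contribution of $\mathcal K_0$, we may remove the cutoff. Indeed, in
$$\mathrm{p.v.}\int(f(w)-f(v))\,a_k(\Gamma(w-v))\,\chi_w(v)\,dv$$
the linear part of $f$ at $w$ cancels. For fixed $t>0$, the remainder contributes $O(t)$ over $|v-w|<t\Delta(w)$, by Lemma 9(d). Over the rest, it typically contributes $o(1)$, by (12).

Put $\Phi_k(w)=\mathrm{p.v.}\int_{J_4}(f(w)-f(v))a_k(\Gamma(w-v))\,dv$. We have shown that
$$\theta\Phi_k-\mathbf c_k'-\Xi_k\to0\quad\text{in measure on }J_2,\qquad\text{where }\|\Xi_k\|_{L^4(J_2)}\le C\eta.\tag{20}$$
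By (C), $\Phi_k$ is bounded in $L^4(J_2)$. Hence $\mathbf c_k'$ is bounded, and the convergence in (20) holds in $L^2(J_2)$.

**Step 3: ellipticity.** Fix $\zeta\in C_c^\infty(\operatorname{int}J_2)$ with $\zeta=1$ on $J_1$. Then
$$\begin{aligned}\Lambda_{a_k}(\zeta f)(w)={}&\zeta(w)\Phi_k(w)+\zeta(w)f(w)\int_{X\setminus J_4}a_k(\Gamma(w-v))\,dv\\&+\mathrm{p.v.}\int_{J_4}f(v)(\zeta(w)-\zeta(v))\,a_k(\Gamma(w-v))\,dv.\end{aligned}$$
Let $\|f\|_\infty$ denote the supremum over $J_4$; it tends to $0$. So the second term tends to $0$ in $L^2(X)$. The third term does too. On $J_3$ it is $O(t+\|f\|_\infty/t)$ for every $t\in(0,1)$, as one sees by splitting at $|v-w|=t$ and using that $f$ is Lipschitz and $a_k$ is even. Off $J_3$ it is $O(\|f\|_\infty(1+|w|)^{-n-1})$. Therefore
$$\theta\Lambda_{a_k}(\zeta f)=\zeta\,(\mathbf c_k'+\Xi_k)+o(1)\quad\text{in }L^2(X).$$

Integrate this against $\zeta$. The left side gives $\theta\int\zeta f\,\Lambda_{a_k}\zeta\to0$, so $|\mathbf c_k'|\le C\eta+o(1)$. By (9) and Plancherel's theorem,
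$$\|\nabla f\|_{L^2(J_1)}\le C\|\Lambda_{a_k}(\zeta f)\|_2\le C\eta+o(1).\qquad∎$$

The constants in Lemmas 12 and 13 do not depend on $\eta$, so the lemmas contradict each other for small $\eta$. Hence no deep sequence exists. This proves Theorem 4, and with it Theorem 1. ∎

## 8. Proof of Theorem 2

We use a product construction; compare [MPV, §6]. Enlarging $W_0$, assume $\dim W_0=d-2$. Choose a subspace $W'\subset W_0$ of dimension $n-1$.

In the plane $W_0^\perp$, let $F_0$ be the four-corner Cantor set of ratio $1/4$ with a corner at $0$. Put $F=\bigcup_{j\ge0}4^jF_0$. Then $\lambda=\mathcal H^1|_F$ is regular of dimension one, and $\mu=\mathcal H^{n-1}|_{W'}\times\lambda$ is regular of dimension $n$.

We have $b\beta_{W'\times F}\ge c>0$ at all points and scales. Indeed, every $n$-plane contains a direction orthogonal to $W'$. So a small value of $b\beta(x,r)$ would give a chain in $F$ with steps much smaller than $r$ and diameter comparable to $r$. The gaps of $F$ forbid this. By (A), $\mu$ is not uniformly rectifiable.

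On differences $(w,z)\in W'\times W_0^\perp$, the projected Riesz kernel is $w(|w|^2+|z|^2)^{-(n+1)/2}$. It vanishes if $n=1$, so let $n\ge2$. Replace its truncation at radius $t$ by
$$s^{-n}\Theta(w/s),\qquad s=(t^2+|z|^2)^{1/2},\quad\Theta(w)=w(1+|w|^2)^{-(n+1)/2}.$$
The difference is $O(t(t+|w|+|z|)^{-n-1})$, which gives uniformly bounded operators by Schur's test.

The function $\Theta$ is odd, and $(1+|w|)^{1/2}\Theta$ and $\nabla\Theta$ are integrable on $W'$. Hence $|\widehat\Theta(\xi)|\le C\min(|\xi|^{1/2},|\xi|^{-1})$. Taking the Fourier transform in $w$ leaves, for each $\xi$, an operator on $L^2(\lambda)$ whose kernel has size
$$s^{-1}|\widehat\Theta(s\xi)|\le C|z|^{-1}\min\big((|z||\xi|)^{1/2},(|z||\xi|)^{-1}\big).$$
Summing over dyadic annuli, Schur's test bounds these operators uniformly in $\xi$ and $t$. Plancherel's theorem completes the proof. ∎

## References

[CMM] R. Coifman, A. McIntosh, Y. Meyer, *L'intégrale de Cauchy définit un opérateur borné sur $L^2$ pour les courbes lipschitziennes*, Ann. of Math. 116 (1982).

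[CMPT] V. Chousionis, J. Mateu, L. Prat, X. Tolsa, *Calderón–Zygmund kernels and rectifiability in the plane*, Adv. Math. 231 (2012).

[CMT] P. Chunaev, J. Mateu, X. Tolsa, *A family of singular integral operators which control the Cauchy transform*, arXiv:1803.02854.

[DS1] G. David, S. Semmes, *Singular integrals and rectifiable sets in $\mathbb R^n$: Beyond Lipschitz graphs*, Astérisque 193 (1991).

[DS2] G. David, S. Semmes, *Analysis of and on uniformly rectifiable sets*, AMS, 1993.

[DT] D. Dąbrowski, X. Tolsa, *The measures with $L^2$-bounded Riesz transform and the Painlevé problem*, arXiv:2402.08615.

[JN] B. Jaye, F. Nazarov, *Reflectionless measures for Calderón–Zygmund operators I*, J. Anal. Math. 135 (2018).

[Lé] J. C. Léger, *Menger curvature and rectifiability*, Ann. of Math. 149 (1999).

[MMV] P. Mattila, M. Melnikov, J. Verdera, *The Cauchy integral, analytic capacity, and uniform rectifiability*, Ann. of Math. 144 (1996).

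[MPV] J. Mateu, L. Prat, J. Verdera, *Capacities associated with scalar signed Riesz kernels, and analytic capacity*, arXiv:1004.2170.

[NTV] F. Nazarov, X. Tolsa, A. Volberg, *On the uniform rectifiability of AD-regular measures with bounded Riesz transform operator: the case of codimension 1*, Acta Math. 213 (2014).

[O] OpenAI, *Riesz transforms and uniform rectifiability in higher codimension*, preprint, 24 September 2026, github.com/openai/math.

[PPT] L. Prat, C. Puliatti, X. Tolsa, *$L^2$-boundedness of gradients of single-layer potentials and uniform rectifiability*, Anal. PDE 14 (2021).

[St] E. M. Stein, *Singular integrals and differentiability properties of functions*, Princeton, 1970.

[To1] X. Tolsa, *Principal values for Riesz transforms and rectifiability*, J. Funct. Anal. 254 (2008).

[To2] X. Tolsa, *Uniform rectifiability, Calderón–Zygmund operators with odd kernel, and quasiorthogonality*, Proc. London Math. Soc. 98 (2009).
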